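\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\Jac{\mathrm{Jac}\,}
\def\bif{\mathrm{bif}}

\title[Typical parameters for the bifurcation measure]{Collet--Eckmann condition, dimension and CLT for the bifurcation measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Graczyk--\'Swi\k{a}tek and Smirnov proved that almost every quadratic polynomial for the harmonic measure of the Mandelbrot set is Collet--Eckmann. We prove this for the bifurcation measure of the moduli space of rational maps of any degree. We also compute the pointwise dimension of that measure, show that it is singular, and obtain a CLT. The method applies to arbitrary holomorphic families, including families of endomorphisms of $\P^k$. No map acts on the parameter space, so we use test functions controlled by positive closed currents, following De Th\'elin and Vigny.
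\end{abstract}

\maketitle

\noindent\textbf{Mathematics Subject Classification (2020): 37F46, 37F80, 32U40, 37A50}

\section{Introduction}

Let $f$ be a rational map of $\P^1$ of degree $d\geq2$ and let $\mu_f$ be its measure of maximal entropy. By the ergodic theorem, $\mu_f$-a.e.\ point $z$ satisfies
\[
\frac1n\sum_{j<n}\delta_{f^j(z)}\to\mu_f
\quad\text{and}\quad
\frac1n\log|(f^n)'(z)|\to\chi(f):=\int\log|f'|\,d\mu_f,
\]
with derivatives in the spherical metric. This says nothing about the finitely many orbits that control the dynamics, those of the critical values. One can hope to reach them by choosing the map at random instead of the point. The first question is then whether a typical map is \emph{Collet--Eckmann}, that is, whether $|(f^n)'(v)|$ grows exponentially for every critical value $v$ in the Julia set. Next come the rate of growth, its fluctuations, and the geometry of the measure used to choose $f$.

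We answer these questions for the canonical measure on the moduli space $\mathcal M_d$ of rational maps of degree $d$. This space has dimension $2d-2$, and $\chi$ is continuous and plurisubharmonic (psh) on it. The \emph{bifurcation measure}, introduced by Bassanelli and Berteloot \cite{BB} after DeMarco \cite{DeM}, is
\[\mu_\bif:=(dd^c\chi)^{2d-2}.\]

\begin{theorem}[Typical rational maps]\label{tm_moduli}
For $\mu_\bif$-a.e.\ $[f]\in\mathcal M_d$, the critical points $c_1,\dots,c_{2d-2}$ of $f$ are distinct and the following hold.
\begin{enumerate}
\item The sequence $(f^n(c_1),\dots,f^n(c_{2d-2}))_n$ is equidistributed with respect to $\mu_f^{\otimes(2d-2)}$.
\item The map $f$ is Collet--Eckmann. More precisely, for every $i$,
\[\lim_{n\to\infty}\frac1n\log|(f^n)'(f(c_i))|=\chi(f).\]
\item We have
\[\lim_{r\to0}\frac{\log\mu_\bif(B([f],r))}{\log r}=(2d-2)\frac{\log d}{\chi(f)}<4d-4.\]
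\end{enumerate}
In particular, $\mu_\bif$ is singular with respect to the Lebesgue measure.
\end{theorem}

For the harmonic measure in the family $z^d+c$, the Collet--Eckmann property is due to Graczyk and \'Swi\k{a}tek \cite{GS1} and Smirnov \cite{Sm}, and the exponent was found in \cite{GS2}. For polynomials, Dujardin and Favre \cite{DF} obtained the topological Collet--Eckmann condition almost everywhere. These works use external rays, which rational maps lack. De Th\'elin, Gauthier and Vigny \cite{DGV} treated one critical value in an algebraic family, for the trace measure of its own bifurcation current, with the lower bound $\frac12\log d$ for the exponent. Ji and Xie \cite{JX} studied typical parameters on algebraic curves. Conversely, Astorg, Gauthier, Mihalache and Vigny \cite{AGMV} showed that suitable Collet--Eckmann maps lie in the support of $\mu_\bif$, so that this support has positive volume. To our knowledge, assertions (2) and (3) and the singularity of $\mu_\bif$ were open in $\mathcal M_d$ for every $d\geq2$.

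\medskip

Let us describe the general setting. Let $X$ be a product of projective spaces, of total dimension $k$. Let $\omega$ be the sum of the Fubini--Study forms, rescaled so that $\int_X\omega^k=1$. A \emph{family} over a complex manifold $\Lambda$ is a holomorphic map $(\lambda,z)\mapsto f_\lambda(z)$ from $\Lambda\times X$ to $X$, where each $f_\lambda$ is a product of endomorphisms of the factors, all of algebraic degree $d\geq2$. Write $\mu_\lambda$ for the Green measure of $f_\lambda$. Its Lyapunov exponents satisfy
\[\chi_1(\lambda)\geq\dots\geq\chi_k(\lambda)\geq\tfrac12\log d\]
by Briend and Duval \cite{BD}, and their sum is $L(\lambda):=\int\log|\Jac f_\lambda|\,d\mu_\lambda$.

A \emph{marked point} is a holomorphic map $a:\Lambda\to X$. We set $a_n(\lambda):=f_\lambda^n(a(\lambda))$. The \emph{bifurcation current} of $a$ is $T_a:=\lim d^{-n}a_n^*\omega$, and it has continuous potentials. Given any positive closed current $S$ of bidimension $(k,k)$ on $\Lambda$, we consider the measure
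\[\nu:=T_a^k\wedge S.\]

\begin{theorem}[Collet--Eckmann condition]\label{tm_CE}
For $\nu$-a.e.\ $\lambda$, the following hold.
\begin{enumerate}
\item The sequence $(a_n(\lambda))_n$ is equidistributed with respect to $\mu_\lambda$.
\item There is $K$ such that $|\Jac f_\lambda(a_n(\lambda))|\geq n^{-K}$ for all large $n$.
\item If $b=a_{n_0}(\lambda)$ with $n_0$ large enough, then
\[\lim_{n\to\infty}\frac1n\log|\Jac f_\lambda^n(b)|=L(\lambda),
\qquad
\liminf_{n\to\infty}\frac1n\log\|(Df_\lambda^n(b))^{-1}\|^{-1}\geq\chi_k(\lambda).\]
\end{enumerate}
\end{theorem}

When $k=1$ and $S$ is a power of a K\"ahler form, this gives the conclusion of \cite{DGV}, with the exact exponent and without algebraicity. In a family of endomorphisms of $\P^k$, the current $dd^cL$ detects instability \cite{BB,BBD} (see also \cite{BJX}), and we obtain the following.

\begin{corollary}\label{cor_Pk}
Take a family of endomorphisms of $\P^k$ over a manifold of dimension $m$ with a K\"ahler form $\beta$, and $1\leq q\leq m$. For $(dd^cL)^q\wedge\beta^{m-q}$-a.e.\ $\lambda$, the orbit of some critical point of $f_\lambda$ has the three properties of Theorem~\ref{tm_CE}.
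\end{corollary}

We then describe the fluctuations of the Jacobian. For a fixed $\lambda$, the observable $\log|\Jac f_\lambda|$ has exponentially decaying correlations with respect to $\mu_\lambda$ (see \cite{DNS,DS2}, applied to each factor of $X$). Hence the limit
\[\sigma(\lambda)^2:=\lim_{n\to\infty}\frac1n\int_X\big(\log|\Jac f_\lambda^n|-nL(\lambda)\big)^2d\mu_\lambda\]
exists and is finite.

\begin{theorem}[CLT]\label{tm_CLT}
Assume that, for $\nu$-a.e.\ $\lambda$, no $a_n(\lambda)$ is a critical point of $f_\lambda$. Then, for every $t\in\R$ and every smooth $\psi$ with compact support in $\Lambda$,
\[\int\psi\exp\Big(it\,\frac{\log|\Jac f_\lambda^n(a(\lambda))|-nL(\lambda)}{\sqrt n}\Big)d\nu\longrightarrow\int\psi\,e^{-t^2\sigma(\lambda)^2/2}\,d\nu.\]
\end{theorem}

This applies to each critical value under $\mu_\bif$, which is locally proportional to the product of the bifurcation currents of all the critical values \cite{DF}. Our last result gives the dimension.

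\begin{theorem}[Dimension]\label{tm_dim}
Take a family of rational maps of degree $d$ over a manifold of dimension $m$, with marked points $a^1,\dots,a^m$. Let $\nu:=(T_{a^1}+\dots+T_{a^m})^m$. Then, for $\nu$-a.e.\ $\lambda$,
\[\lim_{r\to0}\frac{\log\nu(B(\lambda,r))}{\log r}=\frac{m\log d}{\chi(f_\lambda)}.\]
\end{theorem}

This is a parametric form of Ma\~n\'e's formula $\dim\mu_f=\log d/\chi(f)$ \cite{Man}. The bifurcation measure of polynomials of degree $d$ is supported on the connectedness locus, where $\chi=\log d$. So it has dimension $d-1$. For $d=2$, this is Makarov's theorem \cite{Mak} in the case of the Mandelbrot set. We do not claim a dimension formula for families of endomorphisms of $\P^k$ with $k\geq2$.

\medskip

The method comes from the work of De Th\'elin and Vigny \cite{DV} on birational maps, where H\"older functions are not preserved by iteration. Building on the spaces of Dinh and Sibony \cite{DS1,DS2}, they use bounded functions $\psi$ such that $d\psi\wedge d^c\psi$ and $\pm dd^c\psi$ are dominated by positive closed currents with controlled potentials. Such functions can be multiplied, and one iteration costs only a factor $d$. We use the same two inequalities on the parameter space. Exponential mixing of the bifurcation measure is due to De Th\'elin \cite{DT}, and Proposition~\ref{prop_main} below is an estimate of that type. What we need from it is its dependence on the first test function, which may involve the whole orbit up to a given time.

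In \S\ref{sec_background} we fix the notation and in \S\ref{sec_space} we define the test functions. The decorrelation estimate is proved in \S\ref{sec_estimates}. We deduce Theorems~\ref{tm_CE} and \ref{tm_CLT} in \S\ref{sec_CE}. In \S\ref{sec_dim}, a test function built from the parameter derivative of $a_n$ gives transversality almost everywhere, and then Theorems~\ref{tm_dim} and \ref{tm_moduli}.

\section{Background on families and marked points}\label{sec_background}

We refer to \cite{DS2} for Green currents and pluripotential theory. Theorems~\ref{tm_CE}, \ref{tm_CLT} and \ref{tm_dim} are local in $\Lambda$. We fix concentric balls $B\Subset B'$ in a chart, so small that $f_\lambda$ and $a(\lambda)$ have holomorphic lifts in homogeneous coordinates near $\overline{B'}$. We put $\beta:=dd^c\|\lambda\|^2$, and we fix a smooth function $0\leq\psi_0\leq1$, supported in $B$ and equal to $1$ on a smaller concentric ball. It suffices to prove almost everywhere statements for the measure $\psi_0\nu$. The constants $C$ and $D\geq d$ depend only on these data and on $S$, unless we say otherwise.

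Let $F(\lambda,z):=(\lambda,f_\lambda(z))$. We have $d^{-1}F^*\omega=\omega+dd^cu$ with $u$ smooth on $\overline{B'}\times X$. Define
\[g_N:=\sum_{j<N}d^{-j}u\circ F^j,\qquad g:=\lim_N g_N,\]
\[\widehat\omega_N:=d^{-N}(F^N)^*\omega=\omega+dd^cg_N,\qquad\widehat T:=\omega+dd^cg.\]
Then $\|g-g_N\|_\infty\leq Cd^{-N}$. By the chain rule, we can choose $D$ so that
\begin{equation}\label{eq_D}
\|\widehat\omega_N^k\|_{C^3}\leq CD^N,\quad\widehat\omega_N\leq CD^N(\omega+\beta),\quad\|\varphi\circ F^N\|_{C^3}\leq CD^N\|\varphi\|_{C^3}.
\end{equation}

On the fibre $\{\lambda\}\times X$, the measure $\mu_\lambda$ is the $k$-th power of the restriction of $\widehat T$. Let $\mu_{\lambda,N}$ be the $k$-th power of the restriction of $\widehat\omega_N$. Both are probability measures. If $\varphi$ is smooth on $X$ and $\pm dd^c\varphi\leq R$ for a positive closed form $R$, Stokes' formula gives
\begin{equation}\label{eq_fibre}
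|\langle\mu_\lambda-\mu_{\lambda,N},\varphi\rangle|\leq Cd^{-N}\int_XR\wedge\omega^{k-1}.
\end{equation}
For a smooth $\varphi$ on $\overline{B'}\times X$, set
\[\overline\varphi(\lambda):=\langle\mu_\lambda,\varphi(\lambda,\cdot)\rangle,\qquad\mathsf E_N\varphi(\lambda):=\langle\mu_{\lambda,N},\varphi(\lambda,\cdot)\rangle.\]
The function $\overline\varphi$ need not be smooth, but
\begin{equation}\label{eq_means}
\|\overline\varphi-\mathsf E_N\varphi\|_\infty\leq Cd^{-N}\|\varphi\|_{C^2},\qquad\|\mathsf E_N\varphi\|_{C^3}\leq CD^N\|\varphi\|_{C^3}.
\end{equation}

Let $A_n(\lambda):=(\lambda,a_n(\lambda))$ and $\omega_n:=a_n^*\omega$. Then
\begin{equation}\label{eq_pull}
A_n^*\widehat\omega_N=d^{-N}\omega_{n+N},\qquad A_n^*\widehat T=d^nT_a.
\end{equation}
Choose a smooth potential $G_0$ of $\omega_0$ and put $G_n:=G_0+g_n\circ A_0$ and $G:=G_0+g\circ A_0$. These functions are psh and uniformly bounded on $B'$, and
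\[d^{-n}\omega_n=dd^cG_n,\qquad T_a=dd^cG,\qquad\|G-G_n\|_\infty\leq Cd^{-n}.\]
We write $\nu_n:=(dd^cG_n)^k\wedge S$. Finally, we recall the Chern--Levine--Nirenberg inequality: for continuous psh functions $w_1,\dots,w_k$ on $B'$,
\begin{equation}\label{eq_CLN}
\int_{\overline B}dd^cw_1\wedge\dots\wedge dd^cw_k\wedge S\leq C\prod_i\|w_i\|_{L^\infty(B')}.
\end{equation}

\section{A space of test functions}\label{sec_space}

The following is a local version of the conditions used in \cite{DV}.

\begin{definition}
For a smooth real function $\psi$ on $\overline{B'}$, let $[\psi]$ be the infimum of $\|w\|_\infty$ over all smooth psh functions $w$ on $B'$ such that
\begin{equation}\label{eq_test}
d\psi\wedge d^c\psi\leq dd^cw\quad\text{and}\quad\pm dd^c\psi\leq dd^cw.
\end{equation}
For a complex valued $\psi$, set $[\psi]:=[\mathrm{Re}\,\psi]+[\mathrm{Im}\,\psi]$.
\end{definition}

Dividing $\psi$ by a constant $\geq1$ does not increase $[\psi]$. The main point is that these quantities add, rather than multiply, when we combine functions.

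\begin{lemma}\label{lem_chain}
Let $\psi_1,\dots,\psi_l$ be smooth and real. Let $h$ be a smooth real function on $\R^l$ whose first and second partial derivatives are bounded by $\kappa\geq1$ on the image of $(\psi_1,\dots,\psi_l)$. Then
\[[h(\psi_1,\dots,\psi_l)]\leq2l\kappa^2\sum_i[\psi_i].\]
\end{lemma}

\begin{proof}
Let $w_i$ satisfy \eqref{eq_test} for $\psi_i$, and put $\gamma_i:=d\psi_i\wedge d^c\psi_i$ and $\psi:=h(\psi_1,\dots,\psi_l)$. By the Cauchy--Schwarz inequality,
\[\pm(d\psi_i\wedge d^c\psi_j+d\psi_j\wedge d^c\psi_i)\leq\gamma_i+\gamma_j.\]
Hence $d\psi\wedge d^c\psi\leq l\kappa^2\sum\gamma_i$ and $\pm dd^c\psi\leq\kappa\sum dd^cw_i+l\kappa\sum\gamma_i$. So $w:=2l\kappa^2\sum w_i$ satisfies \eqref{eq_test} for $\psi$.
\end{proof}

\begin{example}\label{ex_smooth}
Let $\varphi$ be smooth on $\overline{B'}\times X$. The forms $d\varphi\wedge d^c\varphi$ and $\pm dd^c\varphi$ are bounded by $C(1+\|\varphi\|_{C^2})^2(\omega+\beta)$. As $A_n^*(\omega+\beta)=dd^c(d^nG_n+\|\lambda\|^2)$, we get
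\[[\varphi\circ A_n]\leq C(1+\|\varphi\|_{C^2})^2d^n.\]
With $n=0$, this covers smooth functions of $\lambda$ alone.
\end{example}

\begin{example}\label{ex_qpsh}
Let $v$ be smooth, with $0\leq v\leq\kappa$ for some $\kappa\geq1$, and assume that $dd^cv\geq-dd^cw$ for a smooth psh $w$. Then
\[dv\wedge d^cv=\tfrac12dd^c(v^2)-v\,dd^cv\leq dd^c\big(\tfrac12v^2+\kappa w\big),\qquad\pm dd^cv\leq dd^c(v+2w).\]
Therefore $[v]\leq C\kappa(\kappa+\|w\|_\infty)$.
\end{example}

\section{Preliminary estimates}\label{sec_estimates}

\begin{lemma}\label{lem_approx}
If $\psi$ is smooth and supported in $B$, then $|\langle\nu-\nu_n,\psi\rangle|\leq Cd^{-n}[\psi]$.
\end{lemma}

\begin{proof}
By Stokes' formula,
\[\langle\nu-\nu_n,\psi\rangle=\sum_{i=0}^{k-1}\int(G-G_n)\,dd^c\psi\wedge(dd^cG)^i\wedge(dd^cG_n)^{k-1-i}\wedge S.\]
We conclude with \eqref{eq_test} and \eqref{eq_CLN}.
\end{proof}

The next proposition is our main estimate. If $[\psi]$ is of order $d^j$, then at times $n$ much larger than $j$ the point $a_n(\lambda)$ is almost independent of $\psi$ and has law $\mu_\lambda$.

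\begin{proposition}\label{prop_main}
There are $C>0$ and $0<\theta<1$ with the following property. For all $0\leq j\leq n$, all smooth $\psi$ supported in $B$ and all smooth $\varphi$ on $\overline{B'}\times X$,
\[\Big|\int\psi\,(\varphi\circ A_n-\overline\varphi)\,d\nu\Big|\leq C(1+\|\psi\|_\infty)\big(1+d^{-j}[\psi]\big)\|\varphi\|_{C^3}\,\theta^{n-j}.\]
\end{proposition}

\begin{proof}
We may assume that $\psi$ and $\varphi$ are real, with $|\psi|\leq1$ and $\|\varphi\|_{C^3}\leq1$. Put $M:=1+d^{-j}[\psi]$. Let $N\geq0$ be an integer, to be chosen at the end.

\smallskip\noindent\textbf{Step 1.} By Lemma~\ref{lem_chain} and Example~\ref{ex_smooth}, $[\psi\cdot\varphi\circ A_n]\leq CMd^n$. Lemma~\ref{lem_approx} at time $n+N$ and \eqref{eq_pull} give
\begin{equation}\label{eq_step1}
\int\psi\cdot\varphi\circ A_n\,d\nu=d^{-kn}\int\psi\,A_n^*(\varphi\,\widehat\omega_N^k)\wedge S+O(Md^{-N}).
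\end{equation}

\smallskip\noindent\textbf{Step 2.} We decompose the smooth form $\varphi\,\widehat\omega_N^k$. Its restriction to $\{\lambda\}\times X$ is $h(\lambda,\cdot)\,\omega^k$, where $\|h\|_{C^3}\leq CD^N$. The integral of this restriction is $c(\lambda)$, where $c:=\mathsf E_N\varphi$. On each fibre, solve
\[dd^cU\wedge\omega^{k-1}=(h-c)\,\omega^k,\qquad\int_XU\omega^k=0.\]
The Green operator of $(X,\omega)$ commutes with derivatives in $\lambda$ and maps $C^1(X)$ to $C^2(X)$. So $U$ is smooth on $\overline{B'}\times X$, with $\|U\|_{C^2}\leq CD^N$. On the total space we can thus write
\[\varphi\,\widehat\omega_N^k=c\,\omega^k+dd^cU\wedge\omega^{k-1}+\eta,\]
where $\eta$ vanishes on the fibres and $\|\eta\|_\infty\leq CD^N$.

\smallskip\noindent\textbf{Step 3.} We insert the three terms in \eqref{eq_step1}.

The first one gives $\int\psi c\,d\nu_n$. We have $|c|\leq1$ and $[\psi c]\leq C(Md^j+D^{2N})$. By Lemma~\ref{lem_approx} and \eqref{eq_means},
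\[\int\psi c\,d\nu_n=\int\psi\,\overline\varphi\,d\nu+O\big(Md^{j-n}+D^{2N}d^{-n}+d^{-N}\big).\]

By Stokes' formula and \eqref{eq_CLN}, the second one gives
\[d^{-n}\int U\circ A_n\;dd^c\psi\wedge(dd^cG_n)^{k-1}\wedge S=O(D^NMd^{j-n}).\]

Each monomial of $\eta$ contains some $d\lambda_i$ or $d\overline\lambda_i$. Hence the norm of $\eta$ for the K\"ahler form $\omega+d^n\beta$ is at most $CD^Nd^{-n/2}$, and
\[\pm\eta\leq CD^Nd^{-n/2}(\omega+d^n\beta)^k\]
in the sense of strong positivity. Since $d^{-n}A_n^*(\omega+d^n\beta)=dd^c(G_n+\|\lambda\|^2)$, the third term gives $O(D^Nd^{-n/2})$ by \eqref{eq_CLN}.

The total error is at most $CM(d^{-N}+D^{2N}d^{-(n-j)/2})$. It remains to take $N:=\lfloor\varepsilon(n-j)\rfloor$, where $D^{2\varepsilon}=d^{1/4}$.
\end{proof}

We will apply this to truncations of $\log J$, where $J(\lambda,z):=|\Jac f_\lambda(z)|^2$. The function $J$ is smooth. For a single map, the following estimate is contained in \cite{DNS}. We include a proof because we need it uniformly in $\lambda$.

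\begin{lemma}\label{lem_tail}
There is $\alpha>0$ such that $\mu_\lambda\{J(\lambda,\cdot)\leq\varepsilon\}\leq C\varepsilon^\alpha$ for all $\lambda\in B'$ and $\varepsilon>0$.
\end{lemma}

\begin{proof}
We may assume that $\varepsilon<1/2$. On each fibre, $dd^c\log J\geq-C\omega$. Moreover $0\leq\max\log J\leq C$, because $\int J\omega^k=d^k$. The uniform exponential integrability of quasi-psh functions gives $\alpha'>0$ such that $\{J\leq2\varepsilon\}$ has volume at most $C\varepsilon^{\alpha'}$.

The function $v:=\log(1+J/\varepsilon)$ satisfies $dd^cv\geq-C\omega$ and $0\leq v\leq C|\log\varepsilon|$. Let $0\leq h\leq1$ be smooth, equal to $1$ on $(-\infty,\log2]$ and to $0$ on $[\log3,\infty)$. The computation of Example~\ref{ex_qpsh}, with $C\omega$ in place of $dd^cw$, bounds $\pm dd^ch(v)$ by a positive closed form of mass $O(|\log\varepsilon|)$. By \eqref{eq_fibre} and \eqref{eq_D},
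\[\mu_\lambda\{J\leq\varepsilon\}\leq\langle\mu_\lambda,h(v)\rangle\leq Cd^{-N}|\log\varepsilon|+CD^N\varepsilon^{\alpha'}.\]
Take the largest $N$ such that $D^N\leq\varepsilon^{-\alpha'/2}$.
\end{proof}

\section{Collet--Eckmann condition and CLT}\label{sec_CE}

We start with a law of large numbers for observables that may become singular slowly.

\begin{proposition}\label{prop_LLN}
Let $(\varphi_n)_{n\geq2}$ be smooth real functions on $\overline{B'}\times X$. Assume that $\|\varphi_n\|_{C^3}=O(n^p)$ for some $p$, and that $\|\varphi_n\|_\infty=O(\log n)$. Then
\[\frac1n\sum_{j\leq n}(\varphi_j\circ A_j-\overline{\varphi_j})\to0\qquad\psi_0\nu\text{-a.e.}\]
\end{proposition}

\begin{proof}
Here the constants may depend on the sequence. By \eqref{eq_means}, taking for $N$ a large multiple of $\log j$, the function $c_j:=\mathsf E_N\varphi_j$ satisfies $|c_j-\overline{\varphi_j}|\leq Cj^{-2}$ and $\|c_j\|_{C^3}\leq j^C$. It is enough to treat the averages of $Y_j:=\varphi_j\circ A_j-c_j$.

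Let $i\leq j\leq n$. We have $|Y_i|\leq C\log n$, and $[\psi_0Y_i]\leq n^Cd^i$ by Lemma~\ref{lem_chain} and Example~\ref{ex_smooth}. Proposition~\ref{prop_main} gives
\[\Big|\int\psi_0Y_iY_j\,d\nu\Big|\leq n^C\theta^{j-i}+Cj^{-2}\log n.\]
We use this when $j-i$ exceeds a large multiple of $\log n$, and the trivial bound $C\log^2n$ otherwise. We obtain
\[\int\psi_0\Big(\sum_{j\leq n}Y_j\Big)^2d\nu\leq Cn\log^3n.\]
Hence $\sum_l\big(l^{-2}\sum_{j\leq l^2}Y_j\big)^2$ is integrable, and the averages tend to $0$ almost everywhere along the squares. Between two consecutive squares there are $O(\sqrt n)$ terms, each of size $O(\log n)$. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm_CE}]
Assertion (1) is Proposition~\ref{prop_LLN} for constant sequences, applied to a countable family of smooth functions which is dense in $C^0(X)$.

For (2), take $\varphi:=h(J/\varepsilon)$, where $0\leq h\leq1$ is smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Proposition~\ref{prop_main} with $j=0$ and Lemma~\ref{lem_tail} give, for $\varepsilon\leq1$,
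\[\int_{\{J\circ A_n\leq\varepsilon\}}\psi_0\,d\nu\leq C\varepsilon^\alpha+C\varepsilon^{-3}\theta^n.\]
Put $K:=2/\alpha$ and $\varepsilon=n^{-K}$. By the Borel--Cantelli lemma, almost everywhere
\begin{equation}\label{eq_slow}
J\circ A_n\geq n^{-K}\quad\text{for all large }n.
\end{equation}

For (3), apply Proposition~\ref{prop_LLN} to $\varphi_n:=\frac12\log(J+n^{-2K})$. By monotone convergence, $\overline{\varphi_n}\to L$. By \eqref{eq_slow}, $\varphi_n\circ A_n-\frac12\log J\circ A_n\to0$. If $n_0$ is so large that no $a_n(\lambda)$ with $n\geq n_0$ is critical, we get the first formula.

Now set $\Phi_n:=\log\|\bigwedge^{k-1}Df_\lambda^n\|$. This is a subadditive sequence of functions on $X$. Fix $N\geq1$ and $t>0$. Cut $[0,n)$ into blocks of length $N$, in the $N$ possible ways, and average. This gives
\[\Phi_n(b)\leq\frac1N\sum_{j<n}\max(\Phi_N,-t)(f_\lambda^j(b))+O_{N,t}(1).\]
The function $\max(\Phi_N,-t)$ is continuous, so (1) applies to it. Letting $n$, then $t$, then $N$ tend to infinity, we get
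\[\limsup_{n\to\infty}\frac1n\Phi_n(b)\leq\chi_1(\lambda)+\dots+\chi_{k-1}(\lambda).\]
As $\|(Df_\lambda^n)^{-1}\|^{-1}=|\Jac f_\lambda^n|\,e^{-\Phi_n}$, the second formula follows from the first.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_Pk}]
Let $\mathcal C\subset\Lambda\times\P^k$ be the critical divisor of $F$ and let $\pi$ be the projection on $\Lambda$. By \cite{BB,Ph}, $L$ is continuous and psh, and $dd^cL=\pi_*(\widehat T^k\wedge[\mathcal C])$ up to a positive constant.

Let $\Lambda'$ be the disjoint union of desingularizations of the components of $\mathcal C$. Let $p:\Lambda'\to\Lambda$ and $a:\Lambda'\to\P^k$ be the natural maps. Then $a$ is a marked critical point for the family $(f_{p(\lambda')})$. The current $S:=(dd^c(L\circ p))^{q-1}\wedge p^*\beta^{m-q}$ has bidimension $(k,k)$. Approximating $L$ locally uniformly by smooth psh functions and using the projection formula, we see that $p_*(T_a^k\wedge S)$ and $(dd^cL)^q\wedge\beta^{m-q}$ have the same null sets. It remains to apply Theorem~\ref{tm_CE} on $\Lambda'$.
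\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm_CLT}]
We follow the classical method of Lindeberg, with blocks. By a partition of unity, we may assume that $\psi$ is supported in $B$. The constants may depend on $t$ and $\psi$, and $n$ is large.

\smallskip\noindent\textbf{Step 1: truncation.} Let $v:=\frac12\log J$ and $v_n:=\frac12\log(J+n^{-K_0})$. If $K_0$ is large enough, Lemma~\ref{lem_tail} gives $\|v_n-v\|_{L^2(\mu_\lambda)}\leq C/n$. By \eqref{eq_slow} and the hypothesis, we also have almost everywhere, for $n$ large,
\begin{equation}\label{eq_trunc}
|v_n-v|\circ A_i\leq1/n\quad\text{for all }i\leq n.
\end{equation}
Let $\varphi:=v_n-\mathsf E_Nv_n$, where $N$ is a large multiple of $\log n$. By \eqref{eq_means},
\[|\overline\varphi|\leq n^{-2},\quad|\varphi|\leq C\log n,\quad\|\varphi\|_{C^3}\leq n^C,\quad|\mathsf E_Nv_n-L|\leq C/n.\]
Put $Y_i:=\varphi\circ A_i$, $\ell:=\lfloor\log^5n\rfloor$ and $\Phi:=(\sum_{i<\ell}\varphi\circ F^i)^2$. Define $s:=\ell^{-1}\mathsf E_{N'}\Phi$, where $N'$ is a large multiple of $\ell$. By \eqref{eq_D} and \eqref{eq_means}, there is a constant $D_1$ such that
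\[\|\Phi\|_{C^3}+\|s\|_{C^3}\leq D_1^\ell,\qquad|\ell s-\overline\Phi|\leq n^{-2},\qquad0\leq s\leq C\ell\log^2n.\]
Since $\|\varphi-(v-L)\|_{L^2(\mu_\lambda)}\leq C/n$, we have $s(\lambda)\to\sigma(\lambda)^2$ for every $\lambda$.

\smallskip\noindent\textbf{Step 2: interpolation.} Let $q$ be a large integer independent of $n$. Put $j_0:=2q\ell$, and let $j_1$ be the largest multiple of $\ell$ not exceeding $n$. For $q\ell\leq j\leq j_1$, define
\[\Psi_j:=\psi\exp\Big(\frac{it}{\sqrt n}\sum_{j_0\leq l<j}Y_l-\frac{t^2(j_1-j)}{2n}\,s\Big).\]
These functions are uniformly bounded, and
\begin{equation}\label{eq_shift}
|\Psi_j-\Psi_{j-h}|\leq Ch\,n^{-1/2}\log n.
\end{equation}
For $q$ large we have $[s]\leq d^{q\ell}$. So Lemma~\ref{lem_chain} and Example~\ref{ex_smooth} give $[\Psi_j]\leq n^Cd^j$.

Take a multiple $j$ of $\ell$ with $j_0\leq j<j_1$, and let $Z:=\sum_{j\leq l<j+\ell}Y_l$. Then $Z^2=\Phi\circ A_j$, and Taylor's formula gives
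\[\Psi_{j+\ell}-\Psi_j=\frac{it}{\sqrt n}\Psi_jZ-\frac{t^2}{2n}\Psi_j(Z^2-\ell s)+O(n^{-5/4}).\]

In the second term, replace $\Psi_j$ by $\Psi_{j-q\ell}$, using \eqref{eq_shift}. Proposition~\ref{prop_main} gives
\[\Big|\int\Psi_{j-q\ell}(Z^2-\ell s)\,d\nu\Big|\leq n^CD_1^\ell\theta^{q\ell}+Cn^{-2}.\]
For $q$ large, the integral of the second term is thus $O(n^{-5/4})$.

For the first term, let $h$ be an integer equal to a large multiple of $\log n$. If $l\geq j+h$, Proposition~\ref{prop_main} gives $\int\Psi_jY_l\,d\nu=O(n^{-2})$. If $j\leq l<j+h$, it gives the same bound with $\Psi_{j-h}$ in place of $\Psi_j$, and this replacement costs $O(n^{-1/2}\log^3n)$. So the integral of the first term is $O(n^{-1}\log^4n)$.

There are at most $n/\ell$ blocks. Therefore $\int(\Psi_{j_1}-\Psi_{j_0})\,d\nu=O(1/\log n)$.

\smallskip\noindent\textbf{Step 3: conclusion.} By dominated convergence, $\int\Psi_{j_0}\,d\nu\to\int\psi e^{-t^2\sigma^2/2}d\nu$. By \eqref{eq_trunc}, for almost every $\lambda$,
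\[\sum_{j_0\leq l<j_1}Y_l=\log|\Jac f_\lambda^n(a(\lambda))|-nL(\lambda)+O(\ell\log n).\]
So $\int\Psi_{j_1}\,d\nu$ differs by $o(1)$ from the left-hand side in the theorem.
\end{proof}

\section{Transversality and dimension}\label{sec_dim}

In this section, $\dim\Lambda=k$ and $S=1$. We first show that $a_n$ expands every direction of the parameter space. The underlying comparison of volumes is in the spirit of \cite{BD}.

\begin{proposition}\label{prop_expansion}
There is $\gamma>0$ such that, for $\psi_0\nu$-a.e.\ $\lambda$ and all large $n$,
\[\|Da_n(\lambda)w\|\geq e^{\gamma n}\|w\|\quad\text{for every }w\in T_\lambda\Lambda.\]
\end{proposition}

\begin{proof}
Let $s_1,\dots,s_k$ be the singular values of $Da_n$ for the metrics $\beta$ and $\omega$. Put
\[P:=\prod_i(1+s_i^2),\qquad\rho:=\sum_i\frac1{1+s_i^2},\qquad Q:=\rho P.\]
With $\Omega:=\omega_n+\beta$, we have $\Omega^k=P\beta^k$ and $\rho\,\Omega^k=k\,\Omega^{k-1}\wedge\beta$. In terms of Hilbert--Schmidt norms,
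\[P=\sum_{q=0}^k\big\|{\textstyle\bigwedge^q}Da_n\big\|^2,\qquad Q=\sum_{q=0}^k(k-q)\big\|{\textstyle\bigwedge^q}Da_n\big\|^2.\]
So $P$ and $Q$ are squared norms of holomorphic sections of the pull-back by $a_n$ of a fixed Hermitian bundle on $X$. It follows that $dd^c\log P\geq-C\omega_n$ and $dd^c\log Q\geq-C\omega_n$. Moreover, $1\leq P,Q\leq C^n$ for $n\geq1$.

By Example~\ref{ex_qpsh}, $[\log P]+[\log Q]\leq Cn^2d^n$. Since $\rho=\exp(\log Q-\log P)\leq k$, Lemma~\ref{lem_chain} gives $[\psi_0\rho]\leq Cn^2d^n$. On the other hand, $\nu_{n+N}\leq CD^{kN}d^{-kn}\Omega^k$ by \eqref{eq_D} and \eqref{eq_pull}. Lemma~\ref{lem_approx} and \eqref{eq_CLN} then imply
\begin{align*}
\int\psi_0\rho\,d\nu&\leq Cn^2d^{-N}+CD^{kN}d^{-kn}\int_B\Omega^{k-1}\wedge\beta\\
&\leq Cn^2d^{-N}+CD^{kN}d^{-n}.
\end{align*}
Taking $N=\lfloor\varepsilon n\rfloor$ with $\varepsilon$ small, we find $\gamma>0$ such that $\int\psi_0\rho\,d\nu\leq Ce^{-4\gamma n}$. By the Borel--Cantelli lemma, almost everywhere $\rho\leq e^{-3\gamma n}$ for large $n$. Then all the $s_i$ exceed $e^{\gamma n}$ for large $n$.
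\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm_dim}]
We apply the previous results with $X=(\P^1)^m$, the map $f_\lambda\times\dots\times f_\lambda$ and $a=(a^1,\dots,a^m)$. The measure $T_a^m$ is a constant multiple of $\nu$, and we identify them. All the Lyapunov exponents are equal to $\chi:=\chi(f_\lambda)$.

Replacing $a$ by $a_{n_0}$ multiplies $\nu$ by a constant, and there are countably many choices of $n_0$. So it suffices to treat the typical parameters $\lambda$ for which no $a_n^i(\lambda)$ is critical. Set $b_n^i:=(f_\lambda^n)'(a^i(\lambda))$. By Theorem~\ref{tm_CE}(3), each $\frac1n\log|b_n^i|$ has lower limit at least $\chi$, and their sum tends to $m\chi$. Together with Theorem~\ref{tm_CE}(2), this gives
\begin{equation}\label{eq_each}
|b_n^i|=e^{n\chi+o(n)}\quad\text{and}\quad|f_\lambda'(a_n^i(\lambda))|\geq c\,(n+1)^{-K}.
\end{equation}
From now on, the constants $c,C>0$ may depend on $\lambda$ and on a small number $\varepsilon>0$.

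\smallskip\noindent\textbf{Step 1: transversality.} By the chain rule, $Da_n^i=b_n^i\tau_n^i$, where
\[\tau_n^i:=Da^i(\lambda)+\sum_{j<n}(b_{j+1}^i)^{-1}(\partial_\lambda f_\lambda)(a_j^i(\lambda)).\]
This series is classical for critical values, see \cite{Ts,Le,AGMV}. By \eqref{eq_each}, $\tau_n=(\tau_n^i)_i$ converges to a linear map $\tau$, and $\|\tau_n-\tau\|\leq e^{-n\chi+o(n)}$. If $\tau w=0$, then $\|Da_n(\lambda)w\|\leq e^{o(n)}\|w\|$, so $w=0$ by Proposition~\ref{prop_expansion}. Thus $\tau$ is invertible and
\begin{equation}\label{eq_det}
|\det Da_n(\lambda)|=e^{mn\chi+o(n)}.
\end{equation}

\smallskip\noindent\textbf{Step 2: shadowing.} Let $r_n:=e^{-n(\chi+3\varepsilon)}$. Take $\lambda'\in B(\lambda,r_n)$, fix $i$, and put $\delta_j:=\mathrm{dist}(a_j^i(\lambda'),a_j^i(\lambda))$. We claim that, if $n$ is large, $\delta_j\leq e^{-\varepsilon n}$ for all $j\leq n$. We have $\delta_0\leq Cr_n$ and
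\[\delta_{l+1}\leq\big(|f_\lambda'(a_l^i(\lambda))|+C\delta_l\big)\delta_l+Cr_n.\]
Assume the claim for all $l<j$. By \eqref{eq_each}, the factor in parentheses is then at most $(1+1/n)|f_\lambda'(a_l^i(\lambda))|$. Hence
\[\delta_j\leq Cr_n\sum_{l\leq j}\frac{|b_j^i|}{|b_l^i|}\leq Cn\,r_n\,e^{n(\chi+\varepsilon)}\leq e^{-\varepsilon n},\]
which proves the claim. In particular, $a_n$ maps $B(\lambda,r_n)$ into a small polydisc. On that polydisc, $\omega$ is comparable to the Euclidean form and has a bounded potential, with constants independent of $n$.

\smallskip\noindent\textbf{Step 3: upper bound for the measure.} By \eqref{eq_pull} and Step 2, $d^nT_a$ has a potential on $B(\lambda,r_n)$ which is bounded independently of $n$. In top degree, the Chern--Levine--Nirenberg inequality is invariant under dilations. Therefore
\begin{equation}\label{eq_upper}
\nu(B(\lambda,r_n/2))\leq Cd^{-mn}.
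\end{equation}

\smallskip\noindent\textbf{Step 4: lower bound for the measure.} In the coordinates of the polydisc, $\det Da_n$ is holomorphic on $B(\lambda,r_n)$. The submean inequality and \eqref{eq_det} give
\[\nu_n(B(\lambda,r_n))\geq c\,d^{-mn}r_n^{2m}e^{2mn(\chi-\varepsilon)}=c\,d^{-mn}e^{-8m\varepsilon n}.\]
Let $E_n$ be the set of centres of closed balls $\Delta\subset B$ such that $\nu(\Delta)<n^{-2}\nu_n(\Delta)$. By the Besicovitch covering theorem and \eqref{eq_CLN}, the outer $\nu$-measure of $E_n$ is $O(n^{-2})$. So almost every $\lambda$ belongs to finitely many $E_n$. For such a $\lambda$ and large $n$,
\begin{equation}\label{eq_lower}
\nu(\overline B(\lambda,r_n))\geq c\,n^{-2}d^{-mn}e^{-8m\varepsilon n}.
\end{equation}

Since $\log r_{n+1}/\log r_n\to1$, inequalities \eqref{eq_upper} and \eqref{eq_lower} show that all the limit values of $\log\nu(B(\lambda,r))/\log r$ lie between
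\[\frac{m\log d}{\chi+3\varepsilon}\quad\text{and}\quad\frac{m\log d+8m\varepsilon}{\chi+3\varepsilon}.\]
Letting $\varepsilon\to0$ ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm_moduli}]
As $\chi$ is continuous, $\mu_\bif$ gives no mass to proper analytic subsets. So we can discard the maps having a multiple critical point or a nontrivial automorphism. The rest of $\mathcal M_d$ is covered by countably many charts, each carrying a family with marked critical points $c_1,\dots,c_{2d-2}$. By DeMarco's formula \cite{DeM}, $dd^c\chi$ is a positive constant multiple of $\sum T_{c_i}$. For $a^i:=f(c_i)$ we have $T_{a^i}=d\,T_{c_i}$. Hence $\mu_\bif$ is proportional to the measure of Theorem~\ref{tm_dim}, with $m=2d-2$.

Assertion (1) is Theorem~\ref{tm_CE}(1) for $X=(\P^1)^m$. It excludes every relation $f^n(c_i)=c_j$ with $n\geq1$. Indeed, the orbit of $(c_1,\dots,c_m)$ would then stay in the hypersurface $\{z_j=f^n(z_i)\}$, which has zero $\mu_f^{\otimes m}$-measure because $\mu_f$ has no atom. So no iterate of a critical value is critical, and (2) follows from \eqref{eq_each}.

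The equality in (3) is Theorem~\ref{tm_dim}. By Zdunik's theorem \cite{Zd}, $\chi(f)>\frac12\log d$ unless $f$ is a Latt\`es map. Latt\`es maps have finite critical orbits, so (1) excludes them. This gives the strict inequality. Finally, the density of $\mu_\bif$ with respect to the Lebesgue measure is then infinite $\mu_\bif$-almost everywhere, so $\mu_\bif$ is singular.
\end{proof}

\end{document}
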